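\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\X}{\mathbb{X}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Nin}{\mathcal{N}_{\mathrm{in}}}
\newcommand{\nr}{\operatorname{nr}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[The number of inert nodal domains]{The number of inert nodal domains of Hecke--Maass eigenforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a compact congruence surface with a reflection symmetry, the Hecke--Maass eigenforms of eigenvalue $\lambda^2$ with at most $\eta\lambda$ nodal domains have upper density $O(\sqrt{\eta})$. For even forms the same holds for inert nodal domains. This determines unconditionally the order of magnitude of their number for a typical form, confirming for such forms a prediction of Ghosh, Reznikov and Sarnak. The main input is a sharp bound, on average over the spectrum, for $L^4$ norms along a geodesic.
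\end{abstract}

\maketitle

\section{Introduction}
\subsection{Nodal domains of eigenfunctions on an arithmetic surface}
Let $k$ be a totally real number field with embeddings $\sigma_1,\dots,\sigma_d$, and let $\B$ be a quaternion division algebra over $k$ that is split at $\sigma_1$ and ramified at $\sigma_2,\dots,\sigma_d$. Let $\Gamma\subset \mathrm{PSL}_2(\R)$ be a lattice containing the image of a congruence subgroup of the norm one group $\B^1$, so that $\X=\Gamma\backslash\HH$ is compact. We assume that $\Gamma$ is normalized by a reflection $\tau$ of $\HH$. Cocompact congruence triangle groups are examples, and others can be found in \cite[\S6]{GRS2}.

Let $\{\phi_j\}$ be a real orthonormal basis of $L^2(\X)$ consisting of Hecke--Maass eigenforms (see the Appendix), with
\[
-\Delta\phi_j=\lambda_j^2\phi_j,\qquad \phi_j\circ\tau=\pm\phi_j,\qquad 0=\lambda_0<\lambda_1\leq\lambda_2\leq\ldots .
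\]
We call $\phi_j$ even or odd according to the sign. We write $\N(\phi)$ for the number of nodal domains of $\phi$. For even $\phi$ we write $\Nin(\phi)$ for the number of \emph{inert} nodal domains, i.e., those preserved by $\tau$.

This paper concerns the rate at which these numbers grow. Jang and Jung \cite{JJ} deduced from Quantum Unique Ergodicity (QUE) that $\N(\phi_j)\to+\infty$. In the other direction, Ghosh, Reznikov and Sarnak \cite[Remark 1.5]{GRS2} observed that the work of Toth and Zelditch \cite{TZ} gives
\begin{equation}\label{upper}
\Nin(\phi_j)\ll\lambda_j ,
\end{equation}
and predicted that this is sharp. Our main result proves their prediction for a typical form.

\begin{theorem}\label{main}
There exists $C>0$ such that for every $\eta>0$, each of the sets
\[
\{j~:~\N(\phi_j)\leq\eta\lambda_j\}\quad\text{and}\quad\{j~:~\phi_j\text{ is even},~\Nin(\phi_j)\leq\eta\lambda_j\}
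\]
has upper density at most $C\sqrt{\eta}$. In particular,
\[
\sum_{\lambda_j\leq T,\ \phi_j\text{ even}}\Nin(\phi_j)\asymp T^3 ,
\]
and for any sequence $w_j\to+\infty$, almost all even forms satisfy $\lambda_j/w_j\leq\Nin(\phi_j)\ll\lambda_j$.
\end{theorem}

\begin{remark}
On compact surfaces, the best unconditional lower bound for almost all forms that we know of is a power of $\log\lambda$, due to Zelditch \cite{Zlog} following \cite{JZ}. The bound $\lambda^{\frac{2}{27}-\epsilon}$ for every even form is proved in \cite{GRS2} under the Lindel\"of Hypothesis. For compact segments on the modular surface, Jung \cite{Jung} obtained $\lambda^{\frac18-\epsilon}$ for almost all even forms, and Zenz \cite{Zenz} recently obtained $\lambda^{\frac16-\epsilon}$ for all of them. The bound $\lambda^{1-\epsilon}$ on such segments is derived in \cite{Ki,KKL,Zenz} from unproved $L^p$ restriction estimates.
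\end{remark}

We say that QUE holds for a sequence of normalized eigenfunctions if their microlocal lifts converge to the Liouville probability measure. We also obtain a weaker bound that allows no exceptions.

\begin{theorem}\label{every}
Along any subsequence of $\{\phi_j\}$ for which QUE holds, we have $\N(\phi_j)\gg\lambda_j^{1/2}$.
\end{theorem}

By Lindenstrauss's theorem \cite{Lin}, applied as in \cite{GRS2,JJ}, one may take the full sequence here. His theorem is not needed for Theorem \ref{main}.

\begin{remark}
We do not prove a linear lower bound for every form. Nor do we produce split (non-inert) domains of even forms, which should account for the order $\lambda^2$ predicted for $\N$ in \cite{BS}.
\end{remark}

Fix a compact segment $\beta$ of the axis of $\tau$. We put $u_j=\phi_j|_\beta$ if $\phi_j$ is even, and $u_j=\lambda_j^{-1}\partial_n\phi_j|_\beta$ if $\phi_j$ is odd. Theorem \ref{main} rests on the following estimate.

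\begin{theorem}\label{L4}
For $T\geq1$ we have
\[
\sum_{\lambda_j\leq T}\|u_j\|_{L^4(\beta)}^2\ll T^2 .
\]
\end{theorem}

The sum has $\asymp T^2$ terms. The absence of a factor $T^\epsilon$, or even $\log T$, is what gives the exact order of magnitude in Theorem \ref{main}.

\begin{remark}
We bound a fourth moment by the $L^2$ norm of a theta function. This idea is due to Khayutin, Nelson and Steiner \cite{KS,KNS}, who carried it out in the weight and level aspects. In the eigenvalue aspect, Steiner \cite{St} reduced the fourth moment at a fixed point to a counting problem, which is reported to be open in \cite{AH}. Using Waldspurger's formula instead, Assing and Humphries \cite{AH} proved $\sum_{\lambda_j\leq T}|\phi_j(z)|^4\ll T^{2+\epsilon}$ at Heegner points $z$ of $\Gamma_0(q)\backslash\HH$. Our main contribution is to solve a counting problem of Steiner's type on average along $\beta$, with no loss.
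\end{remark}

\subsection{Sketch of the proof: a fourth moment along the geodesic}
Let $S_\beta(\phi_j)$ be the number of sign changes of $u_j$. By the topological argument of \cite{GRS1,GRS2,JZ}, it is enough to bound $S_\beta$ from below. The moment computation of \cite{JJ} shows that, under QUE, values of $u_j$ a few wavelengths apart are negatively correlated. Negative contributions can only come from the neighborhoods of sign changes, and so (Lemma \ref{mass})
\[
S_\beta(\phi_j)\gg\lambda_j\|u_j\|_{L^4(\beta)}^{-4}.
\]
This use of correlations is taken from \cite{JY,Zenz}.

To prove Theorem \ref{L4}, we average the Siegel theta function of $\B$ over a circle centered at $z\in\beta$, and continue the radius analytically to a point at distance about $1/T$ from $i\pi/2$. The result is a Hilbert modular form whose squared norm dominates a weighted sum of $\phi_j(z)^4$ over $\lambda_j\asymp T$.

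Suppose for simplicity that $k=\mathbb{Q}$. The squared norm is then controlled by the number of pairs of integral quaternions of size $\sqrt{T}$ that have the same reduced norm and move $z$ by the same distance up to $O(1/T)$. We need this number to be $O(T^2)$ on average over $z\in\beta$. The divisor bound gives $O(T^{2+\epsilon})$, and gives a power saving for the pairs whose displacement functions are nearly tangent along $\beta$, apart from a diagonal term. For the other pairs, transversality lets us replace the tolerance $1/T$ by a small negative power of $T$. At that scale, lattice points on a quadric can be counted without losing $T^\epsilon$.

\section{Counting pairs of quaternions of equal norm}
\subsection{Coordinates}\label{coord}
The reflection $\tau$ commensurates $\Gamma$, so it is represented by some $\mathbf{i}\in\B^\times$ with $\mathbf{i}^2=e_1\in k$ and $\sigma_1(e_1)>0$. Choose $\mathbf{j}\in\B^\times$ anticommuting with $\mathbf{i}$ such that $\mathbf{j}^2=e_2$ satisfies $\sigma_1(e_2)>0$. After scaling, $e_1,e_2\in O_k$. After a conjugation, the element $\gamma=n_0+n_1\mathbf{i}+n_2\mathbf{j}+n_3\mathbf{ij}$ acts at $\sigma_1$ by the matrix
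\begin{equation}\label{matrix}
\begin{pmatrix}\tilde x_0+\tilde x_1&\tilde x_2+\tilde x_3\\ \tilde x_2-\tilde x_3&\tilde x_0-\tilde x_1\end{pmatrix},\qquad \tilde x_i=|\sigma_1(c_i)|^{\frac12}\sigma_1(n_i),
\end{equation}
where $(c_0,\dots,c_3)=(1,-e_1,-e_2,e_1e_2)$. Its reduced norm is $\nr\gamma=\sum c_in_i^2$. We have $\beta=\{z_s:s\in I\}$ for a bounded interval $I$, where $z_s=g_si$ and $g_s=\mathrm{diag}(e^{s/2},e^{-s/2})$.

Let $\mathcal{O}$ be the order defined by $n_i\in O_k$. Fix an integer $N\geq3$ such that
\[
\Gamma_0=\{\gamma\in1+N\mathcal{O}~:~\nr\gamma=1\}
\]
maps into $\Gamma$. This group is torsion free and normalized by $\tau$. We put $\X_0=\Gamma_0\backslash\HH$.

For a real matrix $g=(g_{ij})$, let
\[
a(g)=\tfrac12\left(g_{11}+g_{22}+i(g_{12}-g_{21})\right),\qquad b(g)=\tfrac12\left(g_{11}-g_{22}+i(g_{12}+g_{21})\right),
\]
so that $\det g=|a(g)|^2-|b(g)|^2$.

Now let $R_1,\dots,R_d>0$, and assume that $H=R_1\cdots R_d\geq1$. Put $x_i=\tilde x_i/R_1$, and let $a,b$ be the values of $a(\cdot),b(\cdot)$ at $R_1^{-1}g_s^{-1}\gamma g_s$. By \eqref{matrix},
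\[
a=x_0+i\xi,\quad b=x_1+i\zeta,\quad \xi=x_3\cosh s-x_2\sinh s,\quad\zeta=x_2\cosh s-x_3\sinh s .
\]
A prime will always indicate the corresponding quantity for a second quaternion $\gamma'$. When $\nr\gamma=\nr\gamma'$, we put
\[
D=|a|^2-|a'|^2=|b|^2-|b'|^2,\qquad\text{so that}\qquad \partial_sD=-2(\xi\zeta-\xi'\zeta').
\]
Fix a positive integer $q$. We call a pair $\gamma,\gamma'\in q^{-1}\mathcal{O}$ \emph{admissible} if $\nr\gamma=\nr\gamma'$ and $\sigma_v(n_i),\sigma_v(n_i')\ll R_v$ for all $i$ and $v$, with a fixed implied constant. No constant in this section depends on $R_1,\dots,R_d$.

\begin{theorem}\label{count}
For $H^{-2}\leq\eta\leq1$, let $M_s(\eta)$ be the number of admissible pairs with
\begin{equation}\label{conds}
|a|,|b|,|a'|,|b'|\leq1,\qquad |a||b|\leq\eta,\qquad|D|\leq H^{-2}.
\end{equation}
Then
\[
\int_IM_s(\eta)\,ds\ll H^4\eta^{\frac54}.
\]
\end{theorem}

\subsection{Lemmata on lattice points}
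A nonzero element of a fixed fractional ideal has norm $\gg1$. Therefore, among admissible pairs, distinct values of $n_i$ give values of $x_i$ that are $\gg H^{-1}$ apart. For fixed $s$, the points $(\xi,\zeta)$ are then also $\gg H^{-1}$ apart. Likewise, distinct values of $h_i=n_i^2-n_i'^2$ give values of $x_i^2-x_i'^2$ that are $\gg H^{-2}$ apart.

\begin{lemma}\label{divisor}
Each nonzero value of $h_i$ arises from $O_\epsilon(H^\epsilon)$ choices of $(n_i,n_i')$.
\end{lemma}
\begin{proof}
The ideal generated by $q(n_i-n_i')$ divides $q^2h_i$, whose norm is $O(H^2)$. So there are $O_\epsilon(H^\epsilon)$ such ideals. By Dirichlet's unit theorem, each has $O((\log2H)^{d-1})$ generators $n$ with $\sigma_v(n)\ll R_v$ for all $v$.
\end{proof}

We use the classical fact that a fixed nondegenerate quadratic form over $k$ in six variables has
\begin{equation}\label{six}
O(Z^{4d})
\end{equation}
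zeros in $O_k^6$ all of whose conjugates are at most $Z$ in absolute value, for $Z\geq1$. This is a special case of the asymptotic formula in \cite{Sk,FM}.

\begin{lemma}\label{cube}
Let $H^{-\frac12}\ll\delta\leq1$. The number of admissible pairs for which $(x_1,x_2,x_3,x_1',x_2',x_3')$ lies in a given cube of side $\delta$ is $O(\delta^6H^6\log(2/\delta))$.
\end{lemma}
\begin{proof}
With $m_i=n_i-n_i'$ and $p_i=n_i+n_i'$, the equation $\nr\gamma=\nr\gamma'$ reads $\sum c_im_ip_i=0$, and each of the vectors $m,p$ is confined to a box. For each $m$, subtract one solution $p$ from all the others. Then do the same with the roles of $m$ and $p$ exchanged. This shows that it suffices to count the solutions with
\[
\sigma_v(m_i),\sigma_v(p_i)\ll R_v\quad\text{for all }i,v,\qquad\sigma_1(m_i),\sigma_1(p_i)\ll\delta R_1\quad\text{for }i\geq1 .
\]
These satisfy $\sigma_1(m_0p_0)\ll\delta^2R_1^2$. Hence there is a dyadic $\theta\in[\delta^2,1]$ with $\sigma_1(m_0)\ll\theta R_1$ and $\sigma_1(p_0)\ll\theta^{-1}\delta^2R_1$. Since $\delta^2H\gg1$, this leaves $O(\delta^2H^2\log(2/\delta))$ choices of $(m_0,p_0)$.

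For each of them, one more subtraction reduces us to the equation $\sum_{i=1}^3c_im_ip_i=0$. After multiplying all six variables by a suitable unit, all their conjugates are $O((\delta H)^{1/d})$. By \eqref{six} there are $O((\delta H)^4)$ solutions.
\end{proof}

\subsection{Proof of Theorem \ref{count}}
The conditions $|a|,|b|\leq1$ and $|a||b|\leq\eta$ are covered by $O(\log(2/\eta))$ conditions of the form
\begin{equation}\label{AB}
|a|\leq A,\quad|b|\leq B,\qquad\text{where }AB=2\eta\text{ and }\eta\leq A,B\leq2 .
\end{equation}
It therefore suffices to show that the pairs satisfying \eqref{conds} and \eqref{AB} contribute $O(H^4\eta^{4/3})$ to the integral. Put $A_1=A+H^{-1}$ and $B_1=B+H^{-1}$. Then $|a'|\leq A_1$ and $|b'|\leq B_1$, and $A_1B_1\ll\eta+H^{-1}\ll\eta^{1/2}$.

\emph{Step 1: the divisor bound.} Fix $s$ and $(n_2,n_3)$. Once $(n_2',n_3')$ is chosen, the condition $|D|\leq H^{-2}$ leaves $O(1)$ values for $h_1$, and the equality of norms then determines $h_0$. If $h_i\neq0$, we apply Lemma \ref{divisor}. If $h_1=0$, there are $O(B_1H)$ choices of $(n_1,n_1')$, but we must have $||\zeta|-|\zeta'||\leq H^{-1}$. If $h_0=0$, there are $O(A_1H)$ choices of $(n_0,n_0')$, but we must have $||\xi|-|\xi'||\leq H^{-1}$. Up to constants, the numbers of choices are thus at most the following.
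\begin{equation}\label{table}
\begin{array}{c|ccc}
&(n_2',n_3')&(n_1,n_1')&(n_0,n_0')\\ \hline
h_0\neq0,\ h_1\neq0&A_1B_1H^2&H^\epsilon&H^\epsilon\\
h_0\neq0,\ h_1=0&A_1H&B_1H&H^\epsilon\\
h_0=0,\ h_1\neq0&B_1H&H^\epsilon&A_1H\\
h_0=0,\ h_1=0&1&B_1H&A_1H
\end{array}
\end{equation}
So $(n_2,n_3)$ has $O(H^{2+\epsilon}\eta^{1/2})$ completions, and $O(H^2\eta^{1/2})$ completions with $h_0=h_1=0$.

We now count $(n_2,n_3)$ on average over $s$. Suppose that $B\leq A$; the other case is symmetric. Let $\varrho=|(x_2,x_3)|$, which is $O(A)$. As a function of $s$, $\zeta$ has at most two intervals of monotonicity, and $|\zeta|+|\partial_s\zeta|\asymp\varrho$. Hence if $\varrho\neq0$, the set of $s\in I$ with $|\zeta|\leq B$ has measure $O(B/\varrho)$. It follows that
\[
\int_I\#\{(n_2,n_3):|\xi|\leq A,~|\zeta|\leq B\}\,ds\ll1+\sum_{0<\varrho\ll A}\frac{B}{\varrho}\ll1+ABH^2\ll\eta H^2 .
\]
The total contribution is therefore $O(H^{4+\epsilon}\eta^{3/2})$, which is enough when $\eta\leq H^{-1/50}$. The pairs with $h_0=h_1=0$ contribute $O(H^4\eta^{3/2})$ for every $\eta$. From now on we assume that $\eta>H^{-1/50}$ and $(h_0,h_1)\neq(0,0)$.

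\emph{Step 2: nearly tangent pairs.} Let $\nu=H^{-1/20}$. For fixed $s$, we count the pairs with
\begin{equation}\label{tangent}
|\xi\zeta-\xi'\zeta'|\leq\nu^2 .
\end{equation}
There are $O(\nu H^2)$ choices of $(n_2,n_3)$ with $\min(|\xi|,|\zeta|)\leq2\nu$, and each has $O(H^{2+\epsilon})$ completions.

Fix one of the $O(H^2)$ other choices. If $|\zeta'|\geq\nu$ and $\zeta'$ lies in a given interval of length $H^{-1}$, then \eqref{tangent} confines $\xi'$ to an interval of length $O(\nu)$, which leaves $O(\nu H)$ choices of $(n_2',n_3')$. The same is true with $\xi'$ and $\zeta'$ exchanged. Moreover, only $O(\nu H^2)$ choices have $|\zeta'|<\nu$. So the first three entries in the column $(n_2',n_3')$ of \eqref{table} may be replaced by $\nu H^2$, $\nu H$ and $\nu H$.

Altogether, the pairs satisfying \eqref{tangent} contribute $O(\nu H^{4+\epsilon})=O(H^4\eta^{3/2})$.

\emph{Step 3: transversal pairs.} Each remaining pair satisfies
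\begin{equation}\label{trans}
\mu<|\xi\zeta-\xi'\zeta'|\leq2\mu
\end{equation}
for a dyadic $\mu\in[\nu^2/2,1]$. Fix $\mu$ and put $\delta=\mu^2\eta^2$, so that $H^{-1/2}\ll\delta\leq1$.

For a given pair, $D$ is a linear combination of $1$, $e^{2s}$ and $e^{-2s}$, so it has at most two intervals of monotonicity. Hence the set of $s\in I$ where \eqref{conds}, \eqref{AB} and \eqref{trans} hold has measure $O(H^{-2}\mu^{-1})$. If this set contains a point $s_0$, then throughout the interval $|s-s_0|\leq\delta/\mu=\mu\eta^2$ we have
\begin{equation}\label{thick}
\xi,\xi'\ll A,\qquad b,b'\ll B,\qquad\xi\zeta-\xi'\zeta'\ll\mu,\qquad|b|^2-|b'|^2\ll\delta .
\end{equation}
The contribution of these pairs is therefore
\begin{equation}\label{thickened}
\ll\frac{1}{\delta H^2}\int_{I+[-1,1]}\#\{\text{admissible pairs satisfying \eqref{thick}}\}\,ds .
\end{equation}

For fixed $s$, the conditions \eqref{thick} define a region of $\R^6$ in the variables $(b,\xi,b',\xi')$. These are related to $(x_i,x_i')_{1\leq i\leq3}$ by a bounded volume preserving linear map. Given $b$, the variable $b'$ lies in a set of area $O(\delta)$, so the region has volume $O(\delta A^2B^2)=O(\delta\eta^2)$. Also, given all the other variables, $\xi$ lies in an interval of length $\ll\min(1,\mu/|\zeta|)\leq(\mu/|\zeta|)^{1/2}$, so the volume is $O(\delta\mu^{1/2})$ as well. Combining the two bounds, it is $O(\delta\eta^{3/2}\mu^{1/8})$.

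A cube of side $\delta$ that meets the region is contained in a region of the same form with larger constants. So the region meets $O(\delta^{-5}\eta^{3/2}\mu^{1/8})$ cubes of a grid of side $\delta$. By Lemma \ref{cube}, the quantity \eqref{thickened} is
\[
\ll H^4\eta^{\frac32}\mu^{\frac18}\log\frac{2}{\mu\eta}.
\]
The sum of this over dyadic $\mu\leq1$ is $O(H^4\eta^{4/3})$. \qed

\section{\texorpdfstring{$L^4$}{L4} estimates for the restriction to a geodesic}
In this section we prove Theorem \ref{L4}. The facts that we need from the theory of automorphic forms are stated in \S\ref{thetasec} and reviewed in the Appendix.

\subsection{The theta kernel}\label{thetasec}
For a real matrix $g$, let $P(g)=|a(g)|^2+|b(g)|^2$ and $U(g)=2|a(g)||b(g)|$. The eigenvalues of $g^tg$ are $P(g)\pm U(g)$, and $P(g)=\cosh\dist(i,gi)$ for $g\in\SL_2(\R)$. For $z\in\HH$, choose $g_z\in\SL_2(\R)$ with $g_zi=z$. We write $P_z(\gamma)$ and $U_z(\gamma)$ for the values of $P$ and $U$ at $g_z^{-1}\gamma g_z$.

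For $\mathbf{w}=\mathbf{x}+i\mathbf{y}\in\HH^d$, put $Y=y_1\cdots y_d$ and
\[
\mathbf{e}_\gamma(\mathbf{w})=\exp\Big(2\pi i\,\mathbf{x}\cdot(\sigma_v(\nr\gamma))_v-2\pi\sum_{v\geq2}y_v\sigma_v(\nr\gamma)\Big).
\]
The Siegel theta function is
\begin{equation}\label{theta}
\vartheta(\mathbf{w};z,z')=Y\sum_{\gamma\in1+N\mathcal{O}}\mathbf{e}_\gamma(\mathbf{w})e^{-2\pi y_1P(g_z^{-1}\gamma g_{z'})},\qquad z,z'\in\X_0 .
\end{equation}
We use the following three facts.

\begin{enumerate}
\item[(A)] As a function of $\mathbf{w}$, $\vartheta$ transforms with weight $(0,2,\dots,2)$ under a congruence subgroup $\Lambda\subset\SL_2(O_k)$, with automorphy factors of modulus one. Let $\mathfrak{c}\in\SL_2(k)$. Up to a factor of modulus one independent of $z$ and $z'$, the function $\vartheta(\mathfrak{c}\mathbf{w};z,z')$ is given by \eqref{theta} with the indicator function of $1+N\mathcal{O}$ replaced by a bounded function $\Phi_{\mathfrak{c}}$ supported on some $q^{-1}\mathcal{O}$.

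\item[(B)] There is an orthogonal decomposition $L^2(\X_0)=\mathbb{C}\oplus\bigoplus_\omega V_\omega$ with $1\leq\dim V_\omega\ll1$, such that every nonconstant Hecke--Maass eigenform lies in some $V_\omega$. On $V_\omega$, the operator $-\Delta$ is a scalar $\frac14+t_\omega^2$.

\item[(C)] There are mutually orthogonal, finite dimensional spaces $\mathcal{S}_\omega$ of cusp forms for $\Lambda$ of weight $(0,2,\dots,2)$ such that
\[
F_\psi(\cdot\,;z):=\int_{\X_0}\vartheta(\cdot\,;z,z')\psi(z')\,dz'\in\mathcal{S}_\omega\qquad\text{for }\psi\in V_\omega .
\]
For $F\in\mathcal{S}_\omega$, the Fourier coefficient of index $1\in k$ has the form $\rho(F)W_\omega(\mathbf{y})$, where $\rho(F)\in\mathbb{C}$ and
\[
W_\omega(\mathbf{y})=2\sqrt{y_1}K_{it_\omega}(2\pi y_1)\prod_{v\geq2}y_ve^{-2\pi y_v}.
\]
\end{enumerate}
Norms and inner products in $\mathbf{w}$ are taken over $\Lambda\backslash\HH^d$ with respect to $Y^{-2}d\mathbf{x}\,d\mathbf{y}$.

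Let $\varphi_t(r)=P_{-\frac12+it}(\cosh r)$ be the spherical function. The Selberg transform of $e^{-2\pi y\cosh r}$ is
\[
2\pi\int_0^\infty e^{-2\pi y\cosh r}\varphi_t(r)\sinh r\,dr=2y^{-\frac12}K_{it}(2\pi y).
\]
The terms of \eqref{theta} with $\nr\gamma=1$ are those with $\gamma\in\Gamma_0$, so unfolding gives $\rho(F_\psi(\cdot\,;z))=\psi(z)$. Letting $\psi$ run over an orthonormal basis of $V_\omega$, we put
\[
F_\omega=\sum_\psi\overline{\psi(z)}F_\psi(\cdot\,;z),\qquad m_\omega(z)=\sum_\psi|\psi(z)|^2,\qquad\rho_\omega=e^{-\frac{\pi t_\omega}{2}}\max_{F\in\mathcal{S}_\omega,\ \|F\|=1}|\rho(F)| .
\]
Since $\rho(F_\omega)=m_\omega(z)$, for real $t_\omega>0$ we have $\rho_\omega>0$ and
\begin{equation}\label{first}
m_\omega(z)\leq\rho_\omega e^{\frac{\pi t_\omega}{2}}\|F_\omega\| .
\end{equation}
In the rest of this section $T$ is large, and sums over $\omega$ are restricted to $T/2<t_\omega\leq T$. The next bound is standard, and we include a proof for completeness.

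\begin{lemma}\label{weights}
We have $\sum_\omega\rho_\omega^2\ll T^2$.
\end{lemma}
\begin{proof}
Let $J=[T/100,T/50]$ and $w_\omega(y)=e^{\pi t_\omega/2}\sqrt{y}K_{it_\omega}(2\pi y)$. Consider the region where $\mathbf{x}$ lies in a period parallelepiped, $y_1\in J$, and $y_v\in[1,2]$ for $v\geq2$. Since $Y>1$ there, two of its points can only be identified by an upper triangular element of $\Lambda$, and there are $O(1)$ possibilities for that element.

The forms attaining the maxima that define the $\rho_\omega$ are orthonormal. For an interval $J'\subset J$ of length at most $1$, we apply Bessel's inequality to them and to the function $y_1^2\mathbf{1}_{J'}(y_1)e^{2\pi i\,\mathbf{x}\cdot(1,\dots,1)}$ on this region. We obtain
\begin{equation}\label{bessel}
\sum_\omega\rho_\omega^2\Big|\int_{J'}w_\omega(y)\,dy\Big|^2\ll T^2 .
\end{equation}
Bessel's equation gives $w_\omega''\ll|w_\omega|$ on $J$, and hence $\|w_\omega'\|_{L^2(J)}\ll\|w_\omega\|_{L^2(J)}$. Partition $J$ into $O(T)$ intervals $J'$ of equal and sufficiently small length. By Poincar\'e's inequality, $\|w_\omega\|_{L^2(J)}^2\ll\sum_{J'}|\int_{J'}w_\omega|^2$. On the other hand, the asymptotic formula
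\[
e^{\frac{\pi t}{2}}K_{it}(x)=\frac{\sqrt{2\pi}}{(t^2-x^2)^{\frac14}}\Big(\sin\big(t\operatorname{arccosh}\tfrac{t}{x}-\sqrt{t^2-x^2}+\tfrac{\pi}{4}\big)+O(t^{-1})\Big),\quad0<x\leq\tfrac t2,
\]
shows that $\|w_\omega\|_{L^2(J)}^2\gg T$. The lemma follows by summing \eqref{bessel} over $J'$.
\end{proof}

\subsection{Circles of imaginary radius}
Let $\Theta_r(\mathbf{w};z)$ be the mean of $\vartheta(\mathbf{w};z,z')$ over the circle $\dist(z,z')=r$ in $\HH$. On this circle,
\[
P(g_z^{-1}\gamma g_{z'})=P_z(\gamma)\cosh r+U_z(\gamma)\sinh r\cos\theta,
\]
where $\theta$ is the angular coordinate measured from a suitable direction. Therefore
\begin{equation}\label{Theta}
\Theta_r(\mathbf{w};z)=Y\sum_{\gamma\in1+N\mathcal{O}}\mathbf{e}_\gamma(\mathbf{w})e^{-2\pi y_1P_z(\gamma)\cosh r}I_0\left(2\pi y_1U_z(\gamma)\sinh r\right).
\end{equation}
We have $U\leq P$, $|I_0(x)|\leq e^{|\mathrm{Re}\,x|}$, and $\mathrm{Re}\cosh r-|\mathrm{Re}\sinh r|=e^{-|\mathrm{Re}\,r|}\cos(\mathrm{Im}\,r)$. So \eqref{Theta} is holomorphic in the strip $|\mathrm{Im}\,r|<\pi/2$, and the analogue of (A) holds throughout the strip by analytic continuation.

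By reduction theory, $\Lambda\backslash\HH^d$ is covered by finitely many sets $\mathfrak{c}\mathfrak{S}$ with $\mathfrak{c}\in\SL_2(k)$, where
\[
\mathfrak{S}=\bigcup_{y=1,2,4,\ldots}\mathfrak{S}_y,\qquad\mathfrak{S}_y=\{|\mathbf{x}|\leq C,~C^{-1}y\leq y_v\leq Cy\text{ for all }v\}.
\]
Let $\mathcal{E}(\mathbf{w};z)$ be the mean of $\vartheta(\mathbf{w};z,z')$ over $z'\in\X_0$. In the expansions of $\Theta_r$ and $\mathcal{E}$ at $\mathfrak{c}$, the term $\gamma=0$ is the same, namely $\Phi_{\mathfrak{c}}(0)Y$. The sums over $\gamma\neq0$ are bounded on $\mathfrak{S}$, locally uniformly in $z$ and $r$. Hence $r\mapsto\Theta_r-\mathcal{E}$ is a holomorphic function on the strip with values in $L^2$.

Define $\alpha\in(0,\pi/2)$ by $\cos\alpha=1/T$.

\begin{lemma}\label{spectral}
For every $z$, we have
\[
\sum_\omega\frac{m_\omega(z)^2}{\rho_\omega^2}\ll T\,\|\Theta_{i\alpha}(\cdot\,;z)-\mathcal{E}(\cdot\,;z)\|^2 .
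\]
\end{lemma}
\begin{proof}
Let $F\in\mathcal{S}_\omega$. Expanding in $z'$ and using (B) and (C), we see that
\[
\langle\vartheta(\cdot\,;z,z')-\mathcal{E},F\rangle=\sum_\psi\langle F_\psi,F\rangle\overline{\psi(z')},
\]
where $\psi$ runs over an orthonormal basis of $V_\omega$. Taking the mean over a circle gives
\[
\langle\Theta_r-\mathcal{E},F\rangle=\varphi_{t_\omega}(r)\langle F_\omega,F\rangle
\]
for $r>0$, and hence for all $r$ in the strip. So $\varphi_{t_\omega}(i\alpha)F_\omega$ is the orthogonal projection of $\Theta_{i\alpha}-\mathcal{E}$ onto $\mathcal{S}_\omega$, and
\[
\sum_\omega\varphi_{t_\omega}(i\alpha)^2\|F_\omega\|^2\leq\|\Theta_{i\alpha}-\mathcal{E}\|^2 .
\]
In the Mehler--Dirichlet formula we keep only the range $\alpha-1/t\leq\theta\leq\alpha$, and find for $T/2<t\leq T$ that
\[
\varphi_t(i\alpha)=\frac{2}{\pi}\int_0^\alpha\frac{\cosh(t\theta)\,d\theta}{\sqrt{2(\cos\theta-\cos\alpha)}}\gg t^{-\frac12}e^{t\alpha}\gg T^{-\frac12}e^{\frac{\pi t}{2}} .
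\]
Now apply \eqref{first}.
\end{proof}

\begin{lemma}\label{geometric}
We have
\[
\int_I\ \sup_{\dist(z,z_s)\leq1/T}\|\Theta_{i\alpha}(\cdot\,;z)-\mathcal{E}(\cdot\,;z)\|^2\,ds\ll T .
\]
\end{lemma}
\begin{proof}
Fix $\mathfrak{c}$. The terms $\gamma\neq0$ of $\mathcal{E}$ contribute $O(1)$. It therefore suffices to bound the sum over dyadic $y\geq1$ of
\[
\mathcal{I}_y(z)=\int_{\mathfrak{S}_y}\Big|\sum_{\gamma\neq0}\Phi_{\mathfrak{c}}(\gamma)\mathbf{e}_\gamma(\mathbf{w})e^{-2\pi y_1P_z(\gamma)/T}J_0\left(2\pi y_1U_z(\gamma)\sin\alpha\right)\Big|^2d\mathbf{x}\,d\mathbf{y}.
\]
For $\ell\geq0$, let $\mathcal{L}_\ell$ be the set of nonzero $\gamma\in q^{-1}\mathcal{O}$ with
\[
2^{\ell-1}<y\Big(\frac{P_{z_s}(\gamma)}{T}+\sum_{v\geq2}\sigma_v(\nr\gamma)\Big)\leq2^\ell,
\]
where the lower bound is omitted if $\ell=0$. Put $u=yU_{z_s}(\gamma)$. We may take $g_z=g_s(1+O(1/T))$, so for $\gamma\in\mathcal{L}_\ell$ we have
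\begin{equation}\label{perturb}
P_z(\gamma)\asymp P_{z_s}(\gamma),\qquad yU_z(\gamma)=u+O(2^\ell).
\end{equation}

For $x\geq0$, write $J_0(x)=\sum_\pm e^{\pm ix}j_\pm(x)$, where $(x\partial_x)^nj_\pm(x)\ll(1+x)^{-1/2}$ for $n\leq2$. We separate the two signs and the sets $\mathcal{L}_\ell$ by the Cauchy--Schwarz inequality with weights $2^\ell$, and apply Parseval's identity in $\mathbf{x}$. We then majorize the range of $y_1$ by a smooth cutoff at scale $y$, open the square, and integrate by parts twice in $y_1$. Powers of $2^\ell$, including those coming from \eqref{perturb}, are absorbed by the Gaussian factor. This gives, for some $c>0$,
\[
\mathcal{I}_y(z)\ll y^d\sum_{\ell\geq0}e^{-c2^\ell}\Sigma_{y,\ell}(s),\qquad\Sigma_{y,\ell}(s)=\sum_{\substack{\gamma,\gamma'\in\mathcal{L}_\ell\\ \nr\gamma=\nr\gamma'}}\frac{(1+u)^{-\frac12}(1+u')^{-\frac12}}{(1+|u-u'|)^2}.
\]
The right hand side does not depend on $z$. For each value of the norm, group the terms according to the intervals $2^{-d\ell}[n,n+1)$ containing $u$ and $u'$. By Schur's test,
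\begin{equation}\label{schur}
\Sigma_{y,\ell}(s)\ll2^{d\ell}\sum_{\substack{\gamma,\gamma'\in\mathcal{L}_\ell,\ \nr\gamma=\nr\gamma'\\ |u-u'|\leq2^{-d\ell}}}\frac{1}{1+u}.
\end{equation}

We now use the notation of \S\ref{coord} with $R_1^2=2^\ell T/y$ and $R_v^2=2^\ell/y$ for $v\geq2$, so that $H^2=2^{d\ell}T/y^d$. The pairs in \eqref{schur} are admissible, because $\nr$ is positive definite at $\sigma_v$ for $v\geq2$. They satisfy $|a|,|b|,|a'|,|b'|\leq1$ and $u=2^{\ell+1}T|a||b|$. If $D\geq0$, the Cauchy--Schwarz inequality gives
\[
|a||b|=(|a'|^2+D)^{\frac12}(|b'|^2+D)^{\frac12}\geq|a'||b'|+D,
\]
and the case $D\leq0$ is symmetric. Hence $|D|\leq|u-u'|/T\leq H^{-2}$. When $H\geq1$, we decompose $|a||b|$ dyadically and obtain from Theorem \ref{count}
\[
2^{-d\ell}\int_I\Sigma_{y,\ell}(s)\,ds\ll\int_I\Big(M_s(H^{-2})+\sum_{\substack{H^{-2}\leq\eta\leq1\\ \eta\text{ dyadic}}}\frac{M_s(\eta)}{T\eta}\Big)ds\ll H^{\frac32}+\frac{H^4}{T}.
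\]
Since $\B$ is a division algebra, $\nr\gamma\neq0$ for $\gamma\in\mathcal{L}_\ell$, so $\mathcal{L}_\ell$ is empty unless $H\gg1$. If $1\ll H<1$, then $\mathcal{L}_\ell$ has $O(1)$ elements and the final bound remains true. The integral in the lemma is therefore
\[
\ll1+\sum_{\ell\geq0}2^{3d\ell}e^{-c2^\ell}\sum_{\substack{y\text{ dyadic}\\ 1\leq y^d\ll2^{d\ell}T}}\left(T^{\frac34}y^{\frac d4}+Ty^{-d}\right)\ll T.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{L4}]
Lift the $\phi_j$ to $\X_0$, where they are orthonormal up to a fixed constant. Let $\omega(j)$ be such that $\phi_j\in V_{\omega(j)}$, and consider the $j$ with $T/2<t_{\omega(j)}\leq T$. By interior elliptic estimates at scale $1/T$,
\[
|\phi_j(z_s)|^4+|\lambda_j^{-1}\nabla\phi_j(z_s)|^4\ll T^2\int_{\dist(z,z_s)\leq1/T}\phi_j(z)^4\,dz .
\]
Since $\sum_{\omega(j)=\omega}\phi_j(z)^4\ll m_\omega(z)^2$, Lemmas \ref{spectral} and \ref{geometric} give
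\[
\sum_j\rho_{\omega(j)}^{-2}\|u_j\|_{L^4(\beta)}^4\ll T^2 .
\]
By Lemma \ref{weights} and the bound on $\dim V_\omega$, we also have $\sum_j\rho_{\omega(j)}^2\ll T^2$. The Cauchy--Schwarz inequality yields $\sum_j\|u_j\|_{L^4(\beta)}^2\ll T^2$, and we conclude by summing over dyadic $T$.
\end{proof}

\section{Sign changes when QUE holds}
In this section $\phi$ runs through a sequence of normalized real eigenfunctions on $\X_0$, all even or all odd, for which QUE holds. We omit the index from $\phi$, $\lambda$ and $u$, and regard $u$ as a function of $s$. After shrinking $\beta$, we may assume that its length is at most $\frac12$, and that a neighborhood of $\beta$ embeds in $\X$.

\subsection{Mass near the sign changes}
Fix a nonzero $f\in C_0^\infty(I)$ with $0\leq f\leq1$. Let $\nu_\phi$ be the even positive measure on $\R$ defined by
\[
\int G(\xi)\,d\nu_\phi(\xi)=\frac{1}{2\pi}\int G(\xi/\lambda)|\widehat{fu}(\xi)|^2d\xi .
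\]
Its $2n$th moment is $\lambda^{-2n}\|\partial_s^n(fu)\|_2^2$. Jang and Jung \cite[Theorem 3.1 and \S5]{JJ} proved that for each $n\geq0$,
\begin{equation}\label{JJmoments}
\lim_{\lambda\to\infty}\int(1-\xi^{2n})\,d\nu_\phi(\xi)=c_f\int_{-1}^1(1-\xi^{2n})(1-\xi^2)^{\mp\frac12}d\xi,
\end{equation}
where $c_f>0$, and the upper sign is for even $\phi$ and the lower sign for odd $\phi$. (Their proof of this formula is local, and does not use that the fixed point set of $\tau$ separates.)

Formula \eqref{JJmoments} says nothing about the mass of $\nu_\phi$ near $\xi=\pm1$. To remove these frequencies we work with
\[
\Psi(s)=(fu)(s)+(fu)(s+\pi/\lambda).
\]

\begin{lemma}\label{mass}
For all sufficiently large $\lambda$, there is a set $E\subset\R$ with
\[
|E|\ll\lambda^{-1}S_\beta(\phi)\qquad\text{and}\qquad\|\Psi\|_{L^2(E)}\gg1 .
\]
In particular, $S_\beta(\phi)\gg\lambda\|u\|_{L^4(\beta)}^{-4}$.
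\end{lemma}
\begin{proof}
The polynomial $(1-\xi^2)^2\xi^{2n}$ is a linear combination of the polynomials $1-\xi^{2n'}$. So by \eqref{JJmoments}, the positive measures $(1-\xi^2)^2d\nu_\phi$ converge in moments to a measure with compact support, and hence converge weakly to it. The function $\cos^2(\pi\xi/2)/(1-\xi^2)^2$ is bounded and continuous. Therefore for each fixed $x\in\R$,
\[
\int\Psi(s)\Psi(s+x/\lambda)\,ds=\int4\cos^2(\pi\xi/2)\cos(x\xi)\,d\nu_\phi(\xi)\longrightarrow\widehat{p}(x),
\]
where
\[
p(\xi)=4c_f\cos^2(\pi\xi/2)(1-\xi^2)^{\mp\frac12}\mathbf{1}_{[-1,1]}(\xi).
\]
Taking $x=0$, we get $\|\Psi\|_2\ll1$.

The function $p$ is continuous, is smooth near $0$, and is not smooth at $\pm1$. If $\widehat{p}$ were nonnegative, smoothness of $p$ near $0$ would force all moments of $\widehat{p}$ to be finite, and $p$ would be smooth everywhere. Hence $\widehat{p}(x_*)<0$ for some $x_*>0$.

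Let $E$ be the set of points within distance $(x_*+\pi)/\lambda$ of a sign change of $u$ in $I$. Outside $E$ we have $\Psi(s)\Psi(s+x_*/\lambda)\geq0$. So for large $\lambda$,
\[
\tfrac12|\widehat{p}(x_*)|\leq\int_E|\Psi(s)\Psi(s+x_*/\lambda)|\,ds\leq\|\Psi\|_{L^2(E)}\|\Psi\|_2 .
\]
This proves the first assertion. The second follows from $\|\Psi\|_{L^2(E)}\leq2|E|^{1/4}\|u\|_{L^4(\beta)}$.
\end{proof}

\subsection{Non-concentration on small sets}
The following lemma replaces the $L^4$ estimate in the proof of Theorem \ref{every}. It is a variant of the usual kernel argument for restriction estimates, as in \cite{BGT}, and does not use QUE.

\begin{lemma}\label{small}
For each fixed $L\geq1$, all sufficiently large $\lambda$, and every measurable $E\subset\R$, we have
\[
\|\Psi\|_{L^2(E)}^2\leq\frac{C}{L}+C_L\lambda^{\frac12}|E|,
\]
where $C$ does not depend on $L$.
\end{lemma}
\begin{proof}
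Since $\|u\|_\infty\ll\lambda^{1/2}$, we have $\Psi(s)=f(s)(u(s)+u(s+\pi/\lambda))+O(\lambda^{-1/2})$. By duality, it suffices to prove the stated bound for $\mathcal{F}(\phi)^2$, where
\[
\mathcal{F}(\phi)=\int g(s)\left(u(s)+u(s+\pi/\lambda)\right)ds
\]
and $g$ is real, supported in $E\cap\operatorname{supp}f$, with $\|g\|_2\leq1$. We regard $\mathcal{F}$ as a linear functional on $C^\infty(\X_0)$, with the number $\lambda$ held fixed.

Write $\lambda^2=\frac14+t^2$. Let $\chi$ be real and even, with $\chi(0)=1$ and $\widehat{\chi}\in C_0^\infty(-1,1)$, and put $h(r)=\left(\chi(L(r-t))+\chi(L(r+t))\right)^2$. Then $h\geq0$ on $\R\cup i\R$, and $h(t)\to1$. By the pre-trace formula and positivity, $h(t)\mathcal{F}(\phi)^2$ is at most the result of applying $\mathcal{F}$ in both variables to
\[
\sum_{\gamma\in\Gamma_0}\kappa(\dist(z,\gamma z')),\qquad\kappa(\varrho)=\frac{1}{2\pi}\int_0^\infty h(r)\varphi_r(\varrho)\,r\tanh(\pi r)\,dr .
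\]
The function $\kappa$ is supported in $[0,2L]$. For $\gamma\neq1$ the distance is bounded below, and in that range $\partial_\varrho^n\varphi_r(\varrho)\ll_L(1+r)^{n-1/2}$ for $n\leq2$. So these terms contribute $O_L(\lambda^{1/2}\|g\|_1^2)=O_L(\lambda^{1/2}|E|)$.

The term $\gamma=1$ equals $\frac{1}{2\pi}\int_0^\infty h(r)\langle k_r*g,g\rangle\,r\tanh(\pi r)\,dr$, where for $|s|\leq\frac12$
\[
k_r(s)=2l_r(s)+l_r(s+\pi/\lambda)+l_r(s-\pi/\lambda).
\]
Here $l_r=\varphi_r$ in the even case, and $l_r(s)=-\lambda^{-2}\partial_s\varphi_r(s)/\sinh s$ in the odd case. For $r\geq1$ and $0<s\leq1$ we have the standard estimates
\[
\varphi_r(s)=\Big(\frac{2}{\pi r\sinh s}\Big)^{\frac12}\cos\Big(rs-\frac{\pi}{4}\Big)+O\big((rs)^{-\frac32}\big),\qquad\partial_s\varphi_r(s)\ll\frac{r^2s}{(1+rs)^{\frac32}},
\]
together with $|\varphi_r|\leq1$. A shift of $s$ by $\pi/\lambda$ reverses the sign of the cosine, up to an error $O(|r-\lambda|/\lambda)$. Hence in both cases
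\[
k_r(s)\ll(1+|r-\lambda|)(1+\lambda|s|)^{-\frac32}\qquad\text{for }\lambda/2\leq r\leq2\lambda .
\]
The other values of $r$ contribute negligibly, by the decay of $h$. By Young's inequality, the term $\gamma=1$ is $\ll\int_0^\infty h(r)(1+|r-\lambda|)\,dr\ll1/L$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{every}}
We first recall how sign changes produce nodal domains. Let $\mathfrak{g}$ be the genus of $\X$. For even $\phi$, \cite[Theorem 1.1]{GRS2} gives
\begin{equation}\label{topeven}
\N(\phi)\geq\Nin(\phi)\geq\tfrac12S_\beta(\phi)+1-\mathfrak{g}.
\end{equation}
For odd $\phi$ we argue as in \cite{JZ}. The nodal set is a finite graph containing $\beta$, and all its vertices have degree at least $2$. Each sign change of $\partial_n\phi$ on $\beta$ is a singular point, and so is a vertex of degree at least $4$. The number of edges thus exceeds the number of vertices by at least $S_\beta(\phi)$, and Euler's inequality gives
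\begin{equation}\label{topodd}
\N(\phi)\geq S_\beta(\phi)+2-2\mathfrak{g}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Complete the normalized lifts of the $\phi_j$ to an orthonormal eigenbasis of $L^2(\X_0)$. By the quantum ergodicity theorem \cite{Shn,CdV,Zel} and Weyl's law, QUE holds for the $\phi_j$ along a set $\mathcal{J}$ of indices of density one.

We apply Lemma \ref{mass} separately to the even and to the odd forms in $\mathcal{J}$. If $j\in\mathcal{J}$ is large and $S_\beta(\phi_j)\leq3\eta\lambda_j$, then $\|u_j\|_{L^4(\beta)}^2\gg\eta^{-1/2}$. Therefore by Theorem \ref{L4},
\[
\#\{j~:~\lambda_j\leq T,~S_\beta(\phi_j)\leq3\eta\lambda_j\}\ll\sqrt{\eta}\,T^2+o(T^2).
\]
By \eqref{topeven} and \eqref{topodd}, all but finitely many $j$ in either of the two sets in the theorem satisfy $S_\beta(\phi_j)\leq3\eta\lambda_j$. Together with Weyl's law, this proves the density bound.

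The even forms have density $\frac12$. So the remaining assertions follow from \eqref{upper} and the density bound, on taking $\eta$ small and fixed for the first, and letting $\eta\to0$ for the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{every}]
We treat the even and the odd forms separately. Apply Lemma \ref{small} to the set $E$ of Lemma \ref{mass}, with $L$ a sufficiently large constant. We obtain $|E|\gg\lambda_j^{-1/2}$, and hence $S_\beta(\phi_j)\gg\lambda_j^{1/2}$ for all large $j$ in the subsequence. The theorem follows from \eqref{topeven} and \eqref{topodd}.
\end{proof}

\appendix
\section{Hecke--Maass eigenforms and the Shimizu lift}
Here we explain how (A), (B) and (C) of \S\ref{thetasec} follow from known results. Let $\A$ be the ring of adeles of $k$.

\subsection{Hecke eigenspaces}
By strong approximation, $\X_0=\B^1\backslash\B^1(\A)/K$. Here $K=\prod_vK_v$ is the product of $\mathrm{SO}(2)$, the compact groups $\B^1_{\sigma_v}$ for $v\geq2$, and the group of norm one elements of $1+N\widehat{\mathcal{O}}$. For almost all primes $\mathfrak{p}$, the spherical Hecke algebra of $\B^1_{\mathfrak{p}}\cong\SL_2(k_{\mathfrak{p}})$ acts on $L^2(\X_0)$. By a Hecke--Maass eigenform we mean an eigenfunction of $\Delta$ and of almost all of these algebras. This includes the joint eigenfunctions of the usual Hecke operators.

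Let $\pi$ be an infinite dimensional irreducible unitary automorphic representation of $\B^\times(\A)$, and let $\Pi$ be its Jacquet--Langlands transfer to $\mathrm{GL}_2(\A)$, which is cuspidal. Write $\mathrm{Res}\,\pi$ and $\mathrm{Res}\,\Pi$ for the spaces obtained by restricting their automorphic forms to $\B^1(\A)$ and to $\SL_2(\A)$. These depend only on the class $\omega$ of $\pi$ under twisting by characters. We let $V_\omega$ be the space of $K$-fixed vectors in $\mathrm{Res}\,\pi$, and discard the classes with $V_\omega=0$. Together with the constants, the $V_\omega$ span a dense subspace of $L^2(\X_0)$.

Ramakrishnan \cite[Theorem 4.1.2]{Ram} proved that two unitary cuspidal representations of $\mathrm{GL}_2(\A)$ whose adjoint lifts agree at almost all places are twists of each other. Thus distinct classes $\omega$ have different $\SL_2$ Hecke eigenvalues at infinitely many primes. It follows that the $V_\omega$ are mutually orthogonal, that the spaces $\mathrm{Res}\,\Pi$ of distinct classes are mutually orthogonal, and that each nonconstant Hecke--Maass eigenform lies in a single $V_\omega$.

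Finally, $\dim V_\omega\leq\prod_v\dim\pi_v^{K_v}$. The factors are at most $1$ outside a fixed finite set of finite places. At each place in that set, the restriction of $\pi_v$ to $\B_v^1$ has length at most $[k_v^\times:k_v^{\times2}]$. By Bernstein's theorem \cite{Ber}, the dimension of the $K_v$-fixed subspace of an irreducible smooth representation of $\B^1_v$ is bounded in terms of $K_v$ alone. This proves (B).

\subsection{The theta lift}
Let $\mathsf{r}$ be the Weil representation of $\SL_2(\A)$ on the Schwartz space of $\B(\A)$ attached to the quadratic form $\nr$, and put
\[
\theta_\Phi(g,h)=\sum_{\gamma\in\B}(\mathsf{r}(g)\Phi)(\gamma h),\qquad g\in\SL_2(\A),\ h\in\B^1(\A).
\]
This function is left invariant under $\SL_2(k)$. Let $\Phi$ be the product of $e^{-2\pi P(g_z^{-1}\,\cdot\,)}$ at $\sigma_1$, of $e^{-2\pi\nr}$ at the other infinite places, and of the indicator function $\Phi_{\mathrm{fin}}$ of $1+N\widehat{\mathcal{O}}$. Then $\Phi$ has weight $(0,2,\dots,2)$, and $\theta_\Phi$ written in classical coordinates is \eqref{theta}. Statement (A) follows, with $\Phi_{\mathfrak{c}}=\mathsf{r}(\mathfrak{c}^{-1})\Phi_{\mathrm{fin}}$, and with $\Lambda$ given by an open subgroup $K'\subset\SL_2(\widehat{O}_k)$ that fixes $\Phi_{\mathrm{fin}}$.

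Shimizu \cite{Shi} proved that the theta lift of $\pi$ is $\Pi$. Restricted to $\SL_2(\A)$, this says that for $\psi\in\mathrm{Res}\,\pi$ the function
\[
g\longmapsto\int_{\B^1\backslash\B^1(\A)}\theta_\Phi(g,h)\psi(h)\,dh
\]
belongs to $\mathrm{Res}\,\Pi$. (Conventions about contragredients do not matter here, since the contragredient of $\pi$ is a twist of $\pi$.) Let $\mathcal{S}_\omega$ be the space of $K'$-fixed vectors of weight $(0,2,\dots,2)$ in $\mathrm{Res}\,\Pi$. Up to twist, $\Pi$ is spherical with parameter $t_\omega$ at $\sigma_1$, and is the discrete series of weight $2$ at the other infinite places. Its archimedean Whittaker function of this weight is therefore a multiple of $W_\omega$. This proves (C).

\end{document}
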